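\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ta}{\tilde\alpha}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{The Ten Martini Problem for Typical Analytic Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the ten martini problem for typical analytic potentials. For a prevalent and residual set of real analytic $v$, the one-frequency Schr\"odinger operator with potential $\lambda v$ has Cantor spectrum for all $\lambda\ne0$ and all irrational frequencies. The exceptional potentials have infinite codimension. We also prove the dry statement in the subcritical regime: for typical $v$, no subcritical gap is closed at any irrational frequency. No Type I condition is imposed.
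\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ten martini theorem of Avila and Jitomirskaya \cite{AJ09} says that the almost Mathieu operator has Cantor spectrum for every nonzero coupling and every irrational frequency. Its force lies in the quantifiers. One function, the cosine, works for all parameters, so the theorem describes the whole Hofstadter butterfly and not just most lines through it. It is natural to ask which other real analytic $V$ have this property for the operators
\begin{equation}\label{sch}
(H_{V,\alpha,x}u)_j=u_{j+1}+u_{j-1}+V(x+j\alpha)u_j,\qquad j\in\Z .
\end{equation}
For irrational $\alpha$ the spectrum does not depend on $x\in\T=\R/\Z$, and we denote it by $\Sigma_{V,\alpha}$.

Ge, Jitomirskaya and You \cite{GJY} proved Cantor spectrum at all irrational frequencies for the operators they call Type I. Here the complexified Lyapunov exponent has normalized slope one after its first turning point. They conjectured that Type I is generic \cite[Conjecture 1]{GJY}, which would give the ten martini statement for generic potentials. Soon afterwards they removed the Type I condition where the Lyapunov exponent is positive \cite{GJY2}.

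Where the exponent vanishes, the condition cannot simply be removed. Argentieri and Avila \cite{AA} have announced subcritical analytic potentials whose spectra contain intervals. Nor can one count on perturbing into the Type I class. Higher acceleration can survive prevalent perturbations \cite{LWX}, and a subcritical exponent need not have a turning point inside the strip of analyticity.

For a \emph{fixed} frequency, genericity of Cantor spectrum in the zero exponent regime is a classical theme \cite{Eli,Puig,AJ10,A11}. Such results do not solve the ten martini problem for any potential. Each frequency excludes its own set of potentials, and there are uncountably many frequencies. In this paper we show that all these sets together are still negligible.

Let $C_h^\omega$ be the Banach space of bounded holomorphic $1$-periodic functions on $|\Im x|<h$ that are real on $\R$, with the supremum norm $|\cdot|_h$. Put $e_0=1$, $e_{2k-1}=\cos2\pi kx$ and $e_{2k}=\sin2\pi kx$.

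\begin{Definition}[Typical potentials]\label{typ}
A sequence $(a_k)_{k\ge0}$ is \emph{admissible} if $\sum_k a_k|e_k|_h<\infty$ and $a_k\ge e^{-\kappa(k+1)}$ for some $\kappa>0$. Let $\Omega=[-1,1]^{\{0,1,2,\dots\}}$ carry the uniform product measure. A property holds for \emph{typical} $v\in C_h^\omega$ if, for every $v_0\in C_h^\omega$ and every admissible sequence, it holds for
\[
v_\xi=v_0+\sum_{k\ge0}a_k\xi_ke_k
\]
for almost every $\xi\in\Omega$.
\end{Definition}

This is a form of prevalence \cite{HSY}, of the kind used in Avila's global theory \cite{A15}. Our main result is the ten martini theorem, word for word, with a typical function in place of the cosine.

\begin{Theorem}\label{main1}
Let $h>0$. For typical $v\in C_h^\omega$, the spectrum $\Sigma_{\lambda v,\alpha}$ is a Cantor set for every $\lambda\neq0$ and every irrational $\alpha$. The potentials with this property also contain a dense $G_\delta$ subset of $C_h^\omega$.
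\end{Theorem}

Any finite number of further parameters may be added. In this sense the failure of the ten martini statement has infinite codimension.

\begin{Theorem}\label{main2}
Let $F\subset C_h^\omega$ be a finite-dimensional subspace. For typical $v\in C_h^\omega$, and for all $v$ in a dense $G_\delta$ subset of $C_h^\omega$, the spectrum $\Sigma_{\lambda v+f,\alpha}$ is a Cantor set for every $\lambda\ne0$, every $f\in F$ and every irrational $\alpha$.
\end{Theorem}

\begin{Remark}
\begin{enumerate}
\item Theorem \ref{main1} is the case $F=\{0\}$. By a countable intersection, $f$ may also range over all real trigonometric polynomials. So for typical $v$ the conclusion survives arbitrary changes, small or large, of finitely many Fourier coefficients.
\item In view of \cite{AA}, the word ``typical'' cannot be dropped.
\item We use \cite{GJY2} to exclude intervals on which the Lyapunov exponent is positive. For that regime see also \cite{GS,HSYang}. What is new here is the zero exponent regime. The all-frequency results known to us in the literature on that regime assume Type I.
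\end{enumerate}
\end{Remark}

The dry ten martini problem asks whether every gap allowed by gap labelling is open. It has been solved for the noncritical almost Mathieu operator \cite{AYZ} and for noncritical Type I operators \cite{LXZ,Ge}. Let $\rho(E)$ be the rotation number. For $n\ne0$ the \emph{gap with label $n$} is the compact interval
\[
\Gamma_n(V,\alpha)=\{E\in\R:\ 2\rho(E)\equiv n\alpha \bmod 1\}.
\]
It is \emph{closed} if it is a point, and \emph{open} otherwise. Subcritical energies and the exponent $\beta(\alpha)$ are recalled in Section \ref{pre}.

\begin{Theorem}\label{main3}
For typical $v\in C_h^\omega$ the following hold.
\begin{enumerate}
\item For every irrational $\alpha$, no gap $\Gamma_n(v,\alpha)$ is closed at a subcritical energy.
\item If $\beta(\alpha)>0$, the same is true of $\Gamma_n(\lambda v,\alpha)$ for every $\lambda\neq0$.
\end{enumerate}
\end{Theorem}

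\begin{Corollary}\label{small}
There is $c(h)>0$ such that, for typical $v$ with $|v|_h\le c(h)$, all gaps are open for all irrational frequencies.
\end{Corollary}

\begin{Remark}
\begin{enumerate}
\item Again an exceptional set is needed. For $v=2\lambda\cos4\pi x$, all gaps with odd labels are closed.
\item Generic openness of subcritical gaps at a given Diophantine frequency goes back to \cite{MP,Eli,Puig}. A generic statement at arbitrary irrational frequency, based on \cite{AYZ}, is reported in \cite[Section 1.2]{LXZ}. The point of Theorem \ref{main3} is that the exceptional set does not depend on $\alpha$.
\item Our theorems do not decide the problem for any individual potential. In particular, we do not prove Cantor spectrum for every nonconstant trigonometric polynomial, and we make no claim of openness in $v$.
\end{enumerate}
\end{Remark}

Theorems \ref{main1}--\ref{main3} all come from one principle, Theorem \ref{codim}. It is the von Neumann--Wigner rule \cite{vNW} that a double eigenvalue costs two real conditions, in a form where the frequency counts as a single ordinary parameter. This last feature is not evident. The spectrum is in general only H\"older continuous in $\alpha$, and at Liouville frequencies the cocycle at a closed gap need not be reducible.

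\subsection{Structure of the rest of the paper}
Section \ref{strategy} explains the argument, and Section \ref{pre} collects the known results we use. Section \ref{pinned} contains a measure estimate on $\Omega$. Section \ref{mp} gives an all-frequency gap opening lemma and an independence property of squared solutions. These are combined in Section \ref{seccodim}. We prove Theorems \ref{main1} and \ref{main2} in Section \ref{secint}, and Theorem \ref{main3} and Corollary \ref{small} in Section \ref{secdry}.

\section{The strategy}\label{strategy}

{\bf Nodes.} At a closed gap we look for a conjugacy of the Schr\"odinger cocycle to $\pm I$ that is only approximate. At a scale $q$, its error should be $\eta=e^{-\sigma q}$ and its analytic norm should be $\eta^{-o(1)}$. We call this a node. Replacing exact conjugacies by approximate ones in order to treat all frequencies is an idea of \cite{AYZ}, also used in \cite{GJY}.

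{\bf Counting conditions.} We compare two operators that both have this gap closed and whose frequencies differ by at most $\eta$. The averaging of Moser and P\"oschel \cite{MP} shows that two linear functionals of the difference of the potentials vanish, up to $\eta^{1-o(1)}$ and a quadratic term. These functionals change with the scale, so no fixed finite-dimensional family of perturbations is used. However, they live on Fourier modes of order $o(q)$, and varying such modes costs only a factor $\eta^{o(1)}$. Hence $p$ independent conditions have probability $\eta^{p-o(1)}$ when the other parameters are confined to a cell of size $\eta$. If there are $s$ other parameters, the frequency included, there are $O(\eta^{-s})$ cells. The Borel--Cantelli lemma applies when $p>s$.

{\bf Intervals.} An interval in the spectrum contains infinitely many closed gaps. By \cite{GJY2} the Lyapunov exponent vanishes on it, and Kotani theory then provides nodes at all large scales. We show that these gaps give arbitrarily many independent conditions.

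{\bf Single gaps.} One closed gap gives two conditions, which beats the single parameter $\alpha$. If $\beta(\alpha)=0$, the node comes from known reducibility results. If $\beta(\alpha)>0$, we build it from periodic approximants.

\section{Preliminaries}\label{pre}

For a function holomorphic on $|\Im x|<r$ we write $|\cdot|_r$ for its supremum norm there, and $|\cdot|_0$ for the supremum over $\R$. Congruences are modulo $1$ unless stated otherwise, and $\alpha\in[0,1]$. Standard facts quoted without reference can be found in \cite{DF}.

\subsection{Continued fractions}
Let $q_k$ be the denominators of the convergents of an irrational $\alpha$. We call them the \emph{scales} of $\alpha$, and put $\beta(\alpha)=\limsup_k q_k^{-1}\ln q_{k+1}$. If $q$ is a scale, then
\begin{equation}\label{div}
|e^{2\pi ik\alpha}-1|\ge 2/q\qquad\text{for }0<|k|<q .
\end{equation}

\subsection{Cocycles and Lyapunov exponents}
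Put
\[
S_E^V(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix},\qquad
A_j(E,x)=S_E^V(x+(j-1)\alpha)\cdots S_E^V(x),
\]
\[
L_y(E)=\lim_{j\to\infty}\frac1j\int_\T\ln\|A_j(E,x+iy)\|\,dx,\qquad L=L_0 .
\]
For irrational $\alpha$, the function $L$ is continuous \cite{BJ}, and $\frac1j\ln\|A_j(E,x+iy)\|\le L_y(E)+o(1)$ uniformly in $x\in\T$ \cite{Fur}. For real $E$, the function $y\mapsto L_y(E)$ is even, convex and piecewise affine with slopes in $2\pi\Z$. If it is positive and constant near $y=0$, the cocycle is uniformly hyperbolic \cite{A15}. An energy $E\in\Sigma_{V,\alpha}$ is \emph{subcritical} if $L_y(E)=0$ for all small $|y|$.

We also use a consequence of Jensen's formula. If $\phi\not\equiv0$ is $1$-periodic and holomorphic on $|\Im x|<r$, then
\begin{equation}\label{jensen}
\#\{x\in\T:\phi(x)=0\}\le C_r\ln\bigl(|\phi|_r/|\phi|_0\bigr).
\end{equation}

\subsection{Rotation number}
Let $R_\theta$ be the rotation by the angle $2\pi\theta$. A \emph{conjugacy of degree $n$} is an analytic $B:\R\to SL(2,\R)$ with $B(x+1)=\pm B(x)$ whose first column turns by the angle $\pi n$ over $[0,1]$. If $A'(x)=B(x+\alpha)^{-1}A(x)B(x)$, the fibered rotation numbers satisfy
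\begin{equation}\label{rot}
2\rho(\alpha,A)\equiv2\rho(\alpha,A')+n\alpha .
\end{equation}
For rational $\alpha$ we compute $\rho$ along the orbit of $x=0$, and \eqref{rot} still holds. If $|A-R_\theta|_0$ is small, then $2\rho(\alpha,A)\equiv2\theta+O(|A-R_\theta|_0)$.

For Schr\"odinger cocycles, $\rho(E)\in[0,\frac12]$, and $N(E)=1-2\rho(E)$ is the integrated density of states. The cocycle is uniformly hyperbolic exactly when $E\notin\bigcup_x\sigma(H_{V,\alpha,x})$. In that case $2\rho(E)\equiv n\alpha$, where $\pi n$ is the angle by which the unstable direction turns over $\T$. We call $n$ the degree of the unstable direction. Uniform hyperbolicity is an open condition, so for irrational $\alpha$ and $n\neq0$,
\begin{equation}\label{open}
\text{uniform hyperbolicity of degree $n$ at some energy}\ \Longrightarrow\ \Gamma_n(V,\alpha)\text{ is open}.
\end{equation}
For irrational $\alpha$, the function $N$ is continuous, $\Sigma_{V,\alpha}$ is its set of points of increase, and $\Sigma_{V,\alpha}$ has no isolated points.

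\subsection{Three known theorems}
Here $V$ is real analytic and $\alpha$ is irrational.

\begin{Theorem}[{\cite[Theorem 1.1]{GJY2}}]\label{super}
If $V$ is nonconstant, then $\Sigma_{V,\alpha}\cap\overline{\{L>0\}}$ is empty or a Cantor set.
\end{Theorem}

\begin{Theorem}[Kotani theory, see \cite{AJ09} and {\cite[Section 7.1]{GJY}}]\label{kotani}
If $L=0$ on an open interval $I$, there are $B_E(x)\in SL(2,\R)$ and $\psi_E(x)\in\R$, real analytic on $I\times\T$, such that
\[
B_E(x+\alpha)^{-1}S_E^V(x)B_E(x)=R_{\psi_E(x)} .
\]
\end{Theorem}

\begin{Theorem}\label{red}
Let $\beta(\alpha)=0$, and let $\Gamma_n(V,\alpha)=\{E\}$ with $E$ subcritical. Then there is a conjugacy $B$ of degree $n$ with $B(x+\alpha)^{-1}S_E^V(x)B(x)=\pm I$.
\end{Theorem}

Theorem \ref{red} is the usual combination of three facts. Subcritical cocycles are almost reducible \cite{A10,A23}. If $\beta(\alpha)=0$, an almost reducible cocycle with $2\rho\equiv n\alpha$ that is not uniformly hyperbolic is reducible to $\pm\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$; see \cite{Eli,AJ10} for Diophantine $\alpha$ and \cite{A08,LS} for the extension. Finally, $c\ne0$ implies that the gap is open \cite{MP,Puig}. We need Theorem \ref{red} only for the case $\beta(\alpha)=0$ of Theorem \ref{main3}(1) and Corollary \ref{small}.

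\subsection{Periodic operators}\label{per}
Let $\ta$ be rational with denominator $q\ge3$. The spectrum of $H_{V,\ta,x}$ is the set of $E$ with $|\tr A_q(E,x)|\le2$. It consists of $q$ bands, each of length at most $2\pi/q$. The two edges of a gap are both periodic or both antiperiodic eigenvalues of a $q\times q$ matrix. By the Combes--Thomas estimate, at the midpoint of a gap of length $g\le1$,
\begin{equation}\label{ct}
|\tr A_q(E,x)|\ge2+cg^2 .
\end{equation}
If $\ta$ tends to an irrational $\alpha$, the integrated density of states of $H_{V,\ta,0}$ tends pointwise to $N$. Indeed, its moments are Riemann sums for those of $dN$. Finally, by \cite{AMS}, the set $\bigcup_x\sigma(H_{V,\alpha',x})$ is $\frac12$-H\"older continuous in $\alpha'\in\R$ in the Hausdorff metric.

\section{A measure estimate}\label{pinned}

Fix $v_0$ and an admissible sequence. The map $\xi\mapsto v_\xi$ is continuous from the compact space $\Omega$ to $C_h^\omega$.

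\begin{Definition}\label{defpin}
Let $X\subset\Omega$, $p\ge1$ and $0<\eta<1\le G$. A point $\xi\in X$ is \emph{$(p,\eta,G)$-pinned in $X$} if there are a set $\mathcal K\subset[0,G]$ of $p$ integers and real functions $g_1,\dots,g_p$ with $\|g_l\|_{L^\infty(\T)}\le G$ such that:
\begin{enumerate}
\item the matrix $\bigl(\int_\T g_l\,a_ke_k\bigr)_{l\le p,\,k\in\mathcal K}$ has an inverse of norm at most $G$;
\item $\bigl|\int_\T g_l\,(v_{\xi'}-v_\xi)\bigr|\le G\bigl(\eta+|v_{\xi'}-v_\xi|_h^2\bigr)$ for all $l$ and all $\xi'\in X$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{lempin}
For any $X\subset\Omega$, the $(p,\eta,G)$-pinned points lie in a compact set of measure at most $CG^{5p}\eta^p$. Here $C$ depends only on $p$ and $(a_k)$.
\end{Lemma}

\begin{proof}
Let $Z_{\mathcal K}$ be the closure of the set of points pinned with index set $\mathcal K$. Taking weak-$*$ limits of the $g_l$, we see that every $\xi\in Z_{\mathcal K}$ satisfies (1), and satisfies (2) for all $\xi'\in\overline X$.

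Let $\xi,\xi'\in Z_{\mathcal K}$ differ only in the coordinates in $\mathcal K$, and put $d=\max_k|\xi_k-\xi_k'|$. Then $|v_{\xi'}-v_\xi|_h\le Cd$, so (1) and (2) give $d\le CG^2(\eta+d^2)$. Hence
\[
d\le2CG^2\eta\qquad\text{or}\qquad d\ge(2CG^2)^{-1}.
\]
Fix the coordinates outside $\mathcal K$. Cover $[-1,1]^{\mathcal K}$ by $O(G^{2p})$ cubes of side less than $(2CG^2)^{-1}$. The slice of $Z_{\mathcal K}$ meets each cube in a set of diameter at most $2CG^2\eta$. By Fubini's theorem, $Z_{\mathcal K}$ has measure $O(G^{4p}\eta^p)$. There are at most $(G+1)^p$ choices of $\mathcal K$.
\end{proof}

\section{An all-frequency Moser--P\"oschel argument}\label{mp}

In this section $V\in C_h^\omega$ and $\alpha$ is irrational.

\subsection{Opening a gap at a node}

\begin{Definition}[Node]
Let $0<\sigma\le r<h$ and $\e>0$, and let $q$ be a scale of $\alpha$. A real energy $E$ is an \emph{$(r,\sigma,\e)$-node with label $n$ at scale $q$} if there is a conjugacy $B$ of degree $n$, holomorphic on $|\Im x|<r$, such that
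\[
|B|_r\le e^{\e q},\qquad \bigl|B(\cdot+\alpha)^{-1}S_E^VB\mp I\bigr|_0\le e^{-\sigma q}.
\]
\end{Definition}

A node remains a node when $\sigma$ is decreased. We write
\[
G=e^{\e q},\qquad \eta=e^{-\sigma q},
\]
and let $b(x)^T$ be the first row of $B(x)$. The matrix $bb^T$ is $1$-periodic. In an expression $G^C$, the exponent $C$ may change from line to line, but it never depends on $\e$ or $q$. We always take $\e$ so small that $G^C\eta\to0$. We then take $q$ so large that constant factors and powers of $q$ are absorbed into $G$.

\begin{Lemma}\label{twopoint}
Let $E$ be a node with label $n\neq0$. Let $W\in C_h^\omega$, and let $\alpha'$ be irrational with $|\alpha'-\alpha|\le\eta$. Suppose that $\Gamma_n(V+W,\alpha')$ is closed. Then, for every real symmetric matrix $K$ with $\|K\|\le1$ and $\int_\T b^TKb=0$,
\begin{equation}\label{tp}
\Bigl|\int_\T W\,b^TKb\Bigr|\le G^C\bigl(\eta+|W|_h^2\bigr).
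\end{equation}
\end{Lemma}

\begin{proof}
The left side is at most $G^2|W|_h$. So we may assume that $w:=|W|_h\le G^{-C_0}$ for a large constant $C_0$. Put
\[
t=\frac{\int_\T W|b|^2}{\int_\T|b|^2},\qquad Q=\int_\T(W-t)\,bb^T,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Then $|t|\le w$, and $Q$ is symmetric and traceless. Since $\int_\T Wb^TKb=\tr(KQ)$, it suffices to bound $\|Q\|$.

We have
\[
S_{E+t}^{V+W}=S_E^V\Bigl(I+(W-t)\begin{pmatrix}0&0\\1&0\end{pmatrix}\Bigr),\qquad
B^{-1}\begin{pmatrix}0&0\\1&0\end{pmatrix}B=Jbb^T .
\]
By Cauchy's estimate, $\|B(x+\alpha')-B(x+\alpha)\|\le G^C\eta$ on $\R$. Therefore, on $\R$,
\[
B(x+\alpha')^{-1}S_{E+t}^{V+W}(x)B(x)=\pm\bigl(I+X(x)\bigr)+O(G^C\eta),\qquad X=(W-t)Jbb^T .
\]
The matrix $X$ is traceless, its mean is $JQ$, and $|X|_r\le G^Cw$. Define the real traceless matrix
\[
Y(x)=\sum_{0<|k|<q}\frac{\widehat X(k)}{e^{2\pi ik\alpha}-1}\,e^{2\pi ikx}.
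\]
By \eqref{div}, $\|Y\|_{C^1(\T)}\le G^Cw$. The modes of $X$ with $|k|\ge q$ contribute at most $G^Ce^{-2\pi rq}\le G^C\eta$. Hence
\[
Y(x+\alpha')-Y(x)=X(x)-JQ+O(G^C\eta).
\]
Thus $Be^Y$, a conjugacy of degree $n$, takes $(\alpha',S_{E+t}^{V+W})$ to
\[
\pm\bigl(I+JQ+\mathcal R(x)\bigr),\qquad |\mathcal R|_0\le G^C(\eta+w^2).
\]

The matrix $JQ$ is symmetric with eigenvalues $\pm\|Q\|$, and $\|Q\|\le1/10$. Suppose that $\|Q\|>10|\mathcal R|_0$. In an orthonormal eigenbasis of $JQ$, the cone $|y_2|\le|y_1|$ is then mapped strictly into itself. On this cone $|y_1|$ is multiplied by at least $1+\frac45\|Q\|$. So the conjugated cocycle is uniformly hyperbolic, and its unstable direction has degree $0$. The unstable direction of $(\alpha',S_{E+t}^{V+W})$ then has degree $n$, and $\Gamma_n(V+W,\alpha')$ is open by \eqref{open}. This contradicts the hypothesis. Hence $\|Q\|\le10|\mathcal R|_0$, which gives \eqref{tp}.
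\end{proof}

\subsection{Independence of squared solutions}
Let $u_E(j)^T$ be the first row of $A_j(E,0)$. Its two entries form a basis of solutions of $H_{V,\alpha,0}u=Eu$, and they are polynomials in $E$. The products of solutions span the space of sequences
\[
\mathcal Q_E=\bigl\{\bigl(u_E(j)^TKu_E(j)\bigr)_{j\ge0}:\ K\text{ real symmetric}\bigr\}.
\]

\begin{Lemma}\label{indep}
\begin{enumerate}
\item If $V$ is nonconstant, then $\dim\mathcal Q_E=3$ for every real $E$.
\item Let $\mathcal E\subset\R$ be an infinite set of energies at which all solutions are bounded. For every $m$ there are $E_1,\dots,E_m\in\mathcal E$ with $\dim(\mathcal Q_{E_1}+\dots+\mathcal Q_{E_m})\ge2m$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Choose $j\ge1$ with $V(j\alpha)\ne E$. The vectors $u_E(j-1)$, $u_E(j)$, $u_E(j+1)$ have pairwise determinants $\pm1$, $\pm1$ and $\pm(E-V(j\alpha))$. A quadratic form on $\R^2$ that vanishes on three distinct lines is zero.

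(2) Let $\mathcal V$ be a finite-dimensional space of bounded sequences. By induction on $m$, it suffices to find $E\in\mathcal E$ with $\dim(\mathcal V+\mathcal Q_E)\ge\dim\mathcal V+2$. Suppose there is none. The inequality $\dim(\mathcal V+\mathcal Q_E)\le\dim\mathcal V+1$ says that certain minors vanish, and these minors are polynomials in $E$. Since $\mathcal E$ is infinite, the inequality holds for all real $E$.

For $E\ge2|V|_0+10$, the equation has a solution $u_-$ with
\[
\frac1{2E}\le\frac{u_-(j+1)}{u_-(j)}\le\frac2E\qquad(j\ge0).
\]
Any independent solution $u_+$ is unbounded on $j\geq0$, so $u_+^2\notin\mathcal V$. The quotient $(\mathcal V+\mathcal Q_E)/\mathcal V$ is at most one-dimensional, so $u_-^2-cu_+^2\in\mathcal V$ for some $c$. Boundedness forces $c=0$. Thus $\mathcal V$ contains $u_-^2$ for all large $E$. For $E=8^k$ these sequences have distinct rates of decay, so they are linearly independent. This is impossible, because $\mathcal V$ is finite-dimensional.
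\end{proof}

\section{The codimension of closed gaps}\label{seccodim}

\begin{Definition}\label{defdeg}
The pair $(V,\alpha)$ is \emph{$p$-degenerate} if there are nonzero labels $n_1,\dots,n_m$ and numbers $r,\sigma$ such that:
\begin{enumerate}
\item $\Gamma_{n_i}(V,\alpha)=\{E_i\}$ for each $i$, and $\dim(\mathcal Q_{E_1}+\dots+\mathcal Q_{E_m})\ge m+p$;
\item for every $\e>0$ there is an infinite sequence of scales $q$ with $(r,\sigma,\e)$-nodes $E_i^{(q)}$ of label $n_i$, $1\le i\le m$, such that $E_i^{(q)}\to E_i$.
\end{enumerate}
\end{Definition}

Let $F\subset C_h^\omega$ be finite-dimensional. On triples $(\lambda,f,\alpha)\in\R\times F\times[0,1]$ we use the maximum of the three distances.

\begin{Theorem}\label{codim}
Let $\mathcal P\subset(\R\setminus\{0\})\times F\times[0,1]$. Suppose that for every small $\eta$ it can be covered by $O(\eta^{-s})$ sets of diameter at most $\eta$, where $s$ is an integer. Then for typical $v$ there is no $(\lambda,f,\alpha)\in\mathcal P$, with $\alpha$ irrational, such that $(\lambda v+f,\alpha)$ is $(s+1)$-degenerate.
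\end{Theorem}

For a list of labels $\mathbf n=(n_1,\dots,n_m)$ and a set $\mathcal C$ of triples, define
\begin{multline*}
X(\mathbf n,\mathcal C)=\bigl\{\xi'\in\Omega:\ \text{for some }(\lambda',f',\alpha')\in\mathcal C\text{ with $\alpha'$ irrational,}\\
\text{all the gaps }\Gamma_{n_i}(\lambda'v_{\xi'}+f',\alpha')\text{ are closed}\bigr\}.
\end{multline*}

\begin{Proposition}\label{pinning}
Let $\lambda\ne0$, and let $(\lambda v_\xi+f,\alpha)$ be $p$-degenerate with data $\mathbf n,r,\sigma$. Then the following holds for infinitely many of the scales $q$ in Definition \ref{defdeg}, with $\eta=e^{-\sigma q}$. For every set $\mathcal C\ni(\lambda,f,\alpha)$ of diameter at most $\eta$, the point $\xi$ is $(p,\eta,\eta^{-1/(10p)})$-pinned in $X(\mathbf n,\mathcal C)$.
\end{Proposition}

\begin{proof}
Put $V=\lambda v_\xi+f$. Take $\e$ small and a large scale $q$ as in Definition \ref{defdeg}. Let $B_i$ be the conjugacies at the nodes, with first rows $b_i^T$. To a tuple $\mathbf K=(K_1,\dots,K_m)$ of symmetric matrices we associate the function
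\[
g_{\mathbf K}=\sum_{i=1}^mb_i^TK_ib_i,\qquad |g_{\mathbf K}|_r\le G^3\|\mathbf K\|,
\]
where $\|\mathbf K\|$ is the Euclidean norm. The exponents $C$ below depend only on $r,\kappa,m,p$.

\emph{Step 1. Independent functions.} Choose $j_0$ so that the restriction of $\sum_i\mathcal Q_{E_i}$ to $0\le j\le j_0$ has dimension at least $m+p$. Since $E_i^{(q)}\to E_i$, the linear map
\[
(K_i')_i\longmapsto\Bigl(\sum_iu_{E_i^{(q)}}(j)^TK_i'\,u_{E_i^{(q)}}(j)\Bigr)_{0\le j\le j_0}
\]
has $m+p$ singular values bounded below, uniformly for large $q$. The definition of a node gives
\[
A_j(E_i^{(q)},0)B_i(0)=\pm B_i(j\alpha)+O(G^C\eta),\qquad 0\le j\le j_0 .
\]
So, up to an error $O(G^C\eta\|\mathbf K\|)$, the vector $(g_{\mathbf K}(j\alpha))_{j\le j_0}$ is the image of $K_i'=B_i(0)K_iB_i(0)^T$ under this map. It follows that $\mathbf K\mapsto(g_{\mathbf K}(j\alpha))_{j\le j_0}$ has $m+p$ singular values of size at least $G^{-3}$.

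The conditions
\begin{equation}\label{meanzero}
\int_\T b_i^TK_ib_i=0,\qquad 1\le i\le m,
\end{equation}
define a subspace of codimension at most $m$. Hence there are orthonormal tuples $\mathbf K^1,\dots,\mathbf K^p$ satisfying \eqref{meanzero} such that the functions $g_l=g_{\mathbf K^l}$ obey
\begin{equation}\label{lower}
\Bigl|\sum_lc_lg_l\Bigr|_0\ge G^{-4}\qquad\text{for all unit vectors }c\in\R^p .
\end{equation}

\emph{Step 2. Low modes suffice.} Let $D=\lceil2\e q/r\rceil$. The Fourier modes of $\sum_l c_lg_l$ of order greater than $D$ contribute $O(G^3e^{-2\pi rD})=O(G^{-9})$. By \eqref{lower}, some coefficient $\int_\T e_k\sum_l c_lg_l$ with $k\le2D$ has modulus at least $G^{-5}$. Also $a_k\ge e^{-\kappa(2D+1)}\ge G^{-C}$ for $k\le2D$.

So the $p\times(2D+1)$ matrix $(\int_\T g_la_ke_k)$ has all its $p$ singular values at least $G^{-C}$. Its entries are at most $G^C$. By the Cauchy--Binet formula, some $p\times p$ minor has modulus at least $G^{-C}$. The corresponding submatrix has an inverse of norm at most $G^C$. This is condition (1) of Definition \ref{defpin}.

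\emph{Step 3. Comparison of two potentials.} Clearly $\xi\in X(\mathbf n,\mathcal C)$. Let $\xi'\in X(\mathbf n,\mathcal C)$, with associated triple $(\lambda',f',\alpha')$. Then $|\alpha'-\alpha|\le\eta$, and
\[
W:=\lambda'v_{\xi'}+f'-V=\lambda(v_{\xi'}-v_\xi)+O(\eta)\quad\text{in }C_h^\omega .
\]
By \eqref{meanzero}, Lemma \ref{twopoint} applies at each of the $m$ nodes. Summing over $i$ gives
\[
\Bigl|\int_\T g_l(v_{\xi'}-v_\xi)\Bigr|\le G^C\bigl(\eta+|v_{\xi'}-v_\xi|_h^2\bigr).
\]
Thus $\xi$ is $(p,\eta,G^C)$-pinned. Since $C$ does not depend on $\e$, we can choose $\e$ with $C\e\le\sigma/(10p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{codim}]
Let $p=s+1$. Fix a list $\mathbf n$ and a rational $\sigma>0$. For every large integer $q$, cover $\mathcal P$ by $O(\eta^{-s})$ sets $\mathcal C$ of diameter at most $\eta=e^{-\sigma q}$. Consider the points that are $(p,\eta,\eta^{-1/(10p)})$-pinned in $X(\mathbf n,\mathcal C)$ for at least one of these sets. By Lemma \ref{lempin}, they lie in a compact set of measure
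\[
O\bigl(\eta^{-s}\eta^{p-1/2}\bigr)=O\bigl(e^{-\sigma q/2}\bigr).
\]
By the Borel--Cantelli lemma, almost every $\xi$ is such a point for only finitely many $q$. There are countably many pairs $(\mathbf n,\sigma)$. In Definition \ref{defdeg} we may decrease $\sigma$ to a rational number. Proposition \ref{pinning} now gives the result.
\end{proof}

\section{Intervals in the spectrum. Proof of Theorems \ref{main1} and \ref{main2}}\label{secint}

\subsection{From Kotani theory to nodes}

\begin{Proposition}\label{interval}
Let $V\in C_h^\omega$, and let $\alpha$ be irrational. If $L=0$ on an open interval $I$, then $(V,\alpha)$ is $p$-degenerate for every $p$.
\end{Proposition}

\begin{proof}
We have $I\subset\Sigma_{V,\alpha}$, so $\rho$ is continuous and strictly monotone on $I$. Hence $I$ contains infinitely many closed gaps. By Theorem \ref{kotani}, all solutions are bounded for $E\in I$. Lemma \ref{indep}(2) with $m=p$ gives closed gaps $\{E_1\},\dots,\{E_p\}$ satisfying condition (1) of Definition \ref{defdeg}.

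Let $E$ be one of these energies and $n$ its label. Take $B_E,\psi_E$ from Theorem \ref{kotani}. Choose $r<h$, the same for all $p$ energies, so that these functions are bounded and holomorphic on $|\Im x|<2r$. As in \cite[Section 6.1]{GJY}, we solve the cohomological equation approximately. For a scale $q$ put
\[
\Phi_q(x)=\sum_{0<|k|<q}\frac{\widehat\psi_E(k)}{e^{2\pi ik\alpha}-1}\,e^{2\pi ikx}.
\]
For each fixed $k_0$, \eqref{div} gives $|\Phi_q|_r\le C(k_0)+Cqe^{-2\pi rk_0}$. Therefore $|\Phi_q|_r=o(q)$. Moreover,
\[
\bigl|\psi_E-\widehat\psi_E(0)-\Phi_q(\cdot+\alpha)+\Phi_q\bigr|_0\le Ce^{-4\pi rq}.
\]
Let $n'=n-\deg B_E$. By \eqref{rot}, $2\widehat\psi_E(0)\equiv n'\alpha$. So
\[
B(x)=B_E(x)R_{\Phi_q(x)+n'x/2}
\]
has degree $n$, satisfies $|B|_r\le e^{o(q)}$, and conjugates $S_E^V$ to $\pm I+O(e^{-4\pi rq})$. Hence for every $\e>0$, the energy $E$ is an $(r,r,\e)$-node at all large scales.
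\end{proof}

\subsection{Typical potentials}
Suppose that $\Sigma_{V,\alpha}$ is not a Cantor set. Then it contains an open interval. By Theorem \ref{super} and continuity of $L$, we have $L=0$ on this interval; for constant $V$ this is immediate. By Proposition \ref{interval}, $(V,\alpha)$ is $p$-degenerate for all $p$.

For an integer $\ell\geq1$ let
\[
\mathcal P_\ell=\{(\lambda,f,\alpha):\ \ell^{-1}\le|\lambda|\le\ell,\ f\in F,\ |f|_h\le\ell,\ 0\le\alpha\le1\}.
\]
Theorem \ref{codim} applies to $\mathcal P_\ell$ with $s=\dim F+2$. Taking the union over $\ell$ proves the assertion of Theorem \ref{main2} about typical $v$.

\subsection{Residual potentials}
Let $I$ be a nondegenerate compact interval with rational endpoints. Let $\mathcal A(I,\ell)$ be the set of $\alpha\in[0,1]$ at distance at least $1/\ell$ from every rational with denominator at most $2\pi/|I|+2$. Let $\mathcal F(I,\ell)$ be the set of $v\in C_h^\omega$ for which there is $(\lambda,f,\alpha)\in\mathcal P_\ell$, with $\alpha\in\mathcal A(I,\ell)$, such that the transfer matrices of $\lambda v+f$ satisfy
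\begin{equation}\label{bdd}
\|A_j(E,x)\|\le\ell\qquad\text{for all }j\ge0,\ x\in\T,\ E\in I .
\end{equation}
Here $\alpha$ may be rational. The parameters range over a compact set, so $\mathcal F(I,\ell)$ is closed. By Theorems \ref{super} and \ref{kotani}, every $v$ violating the conclusion of Theorem \ref{main2} lies in one of these countably many sets. Every ball of $C_h^\omega$ contains a family $\{v_\xi\}$ as in Definition \ref{typ}. So it suffices to show that typical $v$ lie outside $\mathcal F(I,\ell)$; this set is then nowhere dense.

If \eqref{bdd} holds with $\alpha$ irrational, then $I\subset\Sigma_{\lambda v+f,\alpha}$. We have just shown that this does not happen for typical $v$.

Now let \eqref{bdd} hold with a rational $\alpha\in\mathcal A(I,\ell)$ of denominator $q$, and fix $x$. Then $I$ lies in the spectrum, and $|I|>2\pi/q$. So $I$ contains a band edge $E$. There $\tr A_q=\pm2$ and the powers of $A_q$ are bounded, so $A_q=\pm I$. Thus $E$ is a double periodic or antiperiodic eigenvalue. The $q$-periodic potentials with such an eigenvalue form an algebraic set $Z\subset\R^q$. It is a proper subset, as one sees by taking widely separated values of the potential.

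Choose $m=\dim F+2$ phases $x_1,\dots,x_m$ in distinct orbits. We have shown that, for some $\lambda\neq0$ and $f\in F$,
\[
\bigl(\lambda v(x_i+j\alpha)+f(x_i+j\alpha)\bigr)_{0\le j<q}\in Z,\qquad 1\le i\le m .
\]
Hence the vector $(v(x_i+j\alpha))_{i,j}\in\R^{mq}$ lies in a semialgebraic set of dimension at most
\[
m(q-1)+\dim F+1<mq .
\]
Trigonometric polynomials interpolate arbitrary values at finitely many points. So for $v=v_\xi$ this vector has an absolutely continuous distribution, and the event has probability zero. There are countably many rationals. This completes the proof of Theorem \ref{main2}, and hence of Theorem \ref{main1}. \qed

\section{Subcritical gaps. Proof of Theorem \ref{main3}}\label{secdry}

\subsection{Nodes at Liouville frequencies}
Periodic approximation has been used to open gaps since \cite{CEY}; see \cite{AYZ,LXZ}. The averages of transfer matrices in Step 3 below come from \cite{A10}.

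\begin{Proposition}\label{liouville}
Let $V\in C_h^\omega$ be nonconstant and $\beta(\alpha)>0$. Let $\Gamma_n(V,\alpha)=\{E_0\}$ with $E_0$ subcritical. Then there are $r,\sigma>0$ with the following property. For every $\e>0$ there are infinitely many convergents $\ta$, with denominators $q$, for which $|\alpha-\ta|\le e^{-2\sigma q}$ and there is an $(r,\sigma,\e)$-node $E^{(q)}$ with label $n$ at scale $q$. Moreover, $E^{(q)}\to E_0$.
\end{Proposition}

\begin{proof}
Choose $r$ with $3r<h$ and $L_{\pm3r}(E_0)=0$. Fix $0<\beta_0<\beta(\alpha)$, and consider the convergents with $|\alpha-\ta|\le e^{-\beta_0q}$. Fix $\delta>0$ small in terms of $r$ and $\beta_0$. Let $\e_1>0$ be much smaller than $\delta$. In this proof $G=e^{\e_1q}$, the exponents $C$ depend only on $r$, and $q$ is large.

Let $\tilde A_j$ be the transfer matrices at frequency $\ta$, and put $M=\tilde A_q$ and $\tau=\tr M$. By the uniform upper bound on the lines $\Im x=\pm3r$ and the maximum principle, there is $j_1$ with $|A_{j_1}(E_0,\cdot)|_{3r}<e^{\e_1j_1/2}$. This inequality persists for nearby frequencies and nearby complex energies. By submultiplicativity and Cauchy's estimate, for all $E$ in a neighborhood of $E_0$ independent of $q$,
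\begin{equation}\label{subexp}
|\tilde A_j(E,\cdot)|_{3r}+|\partial_E\tilde A_j(E,\cdot)|_{3r}\le G,\qquad 0\le j\le q .
\end{equation}
Writing $M^+(x)=M(x+\ta)$, we have
\begin{equation}\label{comm}
M^+S_E^V=S_E^VM .
\end{equation}
So $\tau$ is $1/q$-periodic in $x$, and its Fourier expansion gives
\begin{equation}\label{trace}
|\tau(E,x)-\tau(E,0)|\le e^{-rq},\qquad x\in\R .
\end{equation}

Let $[E^-,E^+]$ be the gap of $H_{V,\ta,0}$ on which $2\rho\equiv n\ta$, and let $g=E^+-E^-\geq0$. We have $N(E)<N(E_0)$ for $E<E_0$, and $N(E)>N(E_0)$ for $E>E_0$. The convergence of the densities of states (Section \ref{per}) therefore gives $E^\pm\to E_0$.

\emph{Step 1. The periodic gap is small: $g\le e^{-\delta q}$.} Suppose not, and let $E_1$ be its midpoint. By \eqref{ct}, \eqref{subexp} and \eqref{trace},
\begin{equation}\label{hyp}
|\tau(E,x)|\ge2+e^{-3\delta q}\qquad\text{for }x\in\R,\ |E-E_1|\le e^{-4\delta q}.
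\end{equation}
We may assume $8\delta<\beta_0$. By the H\"older continuity of the spectrum in the frequency, the cocycle at $E_1$ is uniformly hyperbolic for all frequencies between $\ta$ and $\alpha$. The degree $n_1$ of its unstable direction is constant along this segment. At $\ta$ we get $n_1\ta\equiv n\ta$, that is, $n_1=n$ modulo $q$.

To bound $n_1$, write $M(E_1,\cdot)=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and $e=E_1-V$. The unstable direction at frequency $\ta$ is vertical at $|n_1|$ or more points of $\T$, and $b$ vanishes at these points. From \eqref{comm},
\[
c^+=-b,\qquad a^+=d-eb,\qquad e(a^+-a)=-b^+-c .
\]
Hence $|c|_0=|b|_0$ and $|e(a-d)|_0=O(|b|_0)$. Since $V$ is nonconstant, there is a real $x$ at which $|e|\ge\frac12(\max V-\min V)>0$. At this point
\[
\tau^2-4=(a-d)^2+4bc=O(|b|_0^2).
\]
By \eqref{hyp}, $|b|_0\ge e^{-2\delta q}$. Now \eqref{jensen} and \eqref{subexp} give $|n_1|\le C\delta q<q/2$. Therefore $n_1=n$, and $\Gamma_n(V,\alpha)$ is open by \eqref{open}. This is a contradiction.

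\emph{Step 2. The monodromy is almost scalar.} From now on $E=E^-$ and $S=S_E^V$. Let $\tau(E,0)=2\varsigma$, where $\varsigma=\pm1$. Let $\phi^\pm$ be real eigenfunctions at $E^\pm$ with $\phi^\pm(j+q)=\varsigma\phi^\pm(j)$, orthonormal over a period. Let $P$ be the matrix with columns $(\phi^\pm(0),\phi^\pm(-1))^T$.

By \eqref{subexp}, the columns of $\tilde A_j(E,0)P$ are $(\phi^\pm(j),\phi^\pm(j-1))^T+O(Gg)$ for $0\le j\le q$. For a unit vector $z\in\R^2$, orthonormality then gives $1\le\sqrt q\,\bigl(G|Pz|+O(Gg)\bigr)$. So $\|P^{-1}\|\le G^C$. Taking $j=q$ gives $\|M(E,0)-\varsigma I\|\le G^Ce^{-\delta q}$. By \eqref{comm} and \eqref{subexp}, the same bound holds at all points of $\frac1q\Z$.

The Fourier coefficients of $M-\varsigma I$ are $O(Ge^{-6\pi r|k|})$. So those with $|k|\le q/2$ agree with the discrete Fourier coefficients on $\frac1q\Z/\Z$ up to $O(Ge^{-3\pi rq})$, and the others sum to $O(Ge^{-3\pi rq})$. Hence $|M-\varsigma I|_0\le G^Ce^{-\delta q}$. By the three lines theorem,
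\begin{equation}\label{scalar}
|M-\varsigma I|_{2r}\le G^Ce^{-\delta q/3}.
\end{equation}
In the next two steps, $\approx$ denotes equality up to $O(G^Ce^{-\delta q/3})$.

\emph{Step 3. Conjugacy to a rotation.} For each of the $q$ numbers $\zeta$ with $\zeta^q=\varsigma$, put
\[
U_\zeta(x)=\frac1q\sum_{j=0}^{q-1}\zeta^{-j}\tilde A_j(E,x-j\ta).
\]
Then $\sum_\zeta U_\zeta=I$ and $|U_\zeta|_{3r}\le G$. Telescoping gives
\[
SU_\zeta=\zeta U_\zeta^++\frac\zeta q(\varsigma M^+-I).
\]
By \eqref{scalar}, each column $u$ of $U_\zeta$ satisfies $Su\approx\zeta u^+$ on $|\Im x|<2r$. We call $\zeta$ its multiplier. Expanding $\det\sum_\zeta U_\zeta=1$, we find columns $u,u'$, with multipliers $\zeta,\zeta'$, such that $\Delta=\det(u,u')$ satisfies $|\Delta(0)|\ge q^{-2}$.

Since $\det S=1$, we have $\Delta\approx\zeta\zeta'\Delta^+$. The number $1-\zeta\zeta'e^{2\pi ik\ta}$ vanishes for exactly one residue class of $k$ modulo $q$, and has modulus at least $4/q$ otherwise. Let $k_1$ represent this class, with $|k_1|\le q/2$. The other members of the class have $|k|\ge q/2$ and contribute negligibly. So
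\begin{equation}\label{mode}
\Delta(x)\approx\widehat\Delta(k_1)e^{2\pi ik_1x}\qquad\text{on }|\Im x|<r .
\end{equation}
Thus $\frac12q^{-2}\le|\widehat\Delta(k_1)|\le G^Ce^{-6\pi r|k_1|}$, and $|k_1|\le C\e_1q$. Replace $u'$ by $e^{-2\pi ik_1x}u'$. Its multiplier becomes $\bar\zeta$, its norm on $|\Im x|<3r$ is at most $G^C$, and $\Delta(0)$ is unchanged.

Write $\bar u(x)$ for $\overline{u(\bar x)}$. For $|\mu|=1$, the vector $w=u+\mu\bar u'$ has multiplier $\zeta$. At $x=0$,
\[
\det(w,\bar w)=\det(u,\bar u)+\det(\bar u',u')+2i\,\Im\bigl(\bar\mu\Delta(0)\bigr).
\]
For one of the two choices $\mu=\pm i\Delta(0)/|\Delta(0)|$, this has modulus at least $2q^{-2}$. Then the matrix
\[
U=\Bigl(\frac{w+\bar w}2,\ \pm\frac{w-\bar w}{2i}\Bigr)
\]
is real on $\R$, and for a suitable sign $\det U(0)\ge q^{-2}$. It satisfies $SU\approx U^+R_\theta$ for some $\theta\in\frac1{2q}\Z$. The argument for \eqref{mode}, now with $k_1=0$, shows that $\det U\approx\det U(0)$ on $|\Im x|<r$. So $B_0=U/\sqrt{\det U}$ is a conjugacy with
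\[
|B_0|_r\le G^C,\qquad (B_0^+)^{-1}SB_0\approx R_\theta .
\]
One entry of the first column of $U$ has supremum at least $G^{-C}$ on $\R$. This entry has at least $|\deg B_0|$ zeros on $\T$. By \eqref{jensen}, $|\deg B_0|\le C\e_1q$.

\emph{Step 4. Conjugacy to $\pm I$.} Put $n'=n-\deg B_0$. At $E=E^-$ we have $2\rho\equiv n\ta$. So \eqref{rot} shows that $2\theta$ and $n'\ta$ agree modulo $1$ up to an exponentially small error. Both lie in $\frac1q\Z$, hence $2\theta\equiv n'\ta$. Then $B(x)=B_0(x)R_{n'x/2}$ has degree $n$, and
\[
|B|_r\le G^C,\qquad B(x+\ta)^{-1}S(x)B(x)\approx\pm I\quad\text{on }\R .
\]
Replacing $\ta$ by $\alpha$ changes the last expression by at most $G^Ce^{-\beta_0q}$. Therefore $E^{(q)}=E^-$ is an $(r,\delta/4,C\e_1)$-node with label $n$. Since $\e_1$ is arbitrarily small, the proposition holds with $\sigma=\delta/4$.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
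Typical $v$ are nonconstant. Let $V$ be nonconstant, and let $\Gamma_n(V,\alpha)$ be closed at a subcritical energy. Then $(V,\alpha)$ is $2$-degenerate, with $m=1$. Indeed, condition (1) of Definition \ref{defdeg} is Lemma \ref{indep}(1). Condition (2) follows from Theorem \ref{red} if $\beta(\alpha)=0$, and from Proposition \ref{liouville} if $\beta(\alpha)>0$. Part (1) is now Theorem \ref{codim} for $\mathcal P=\{1\}\times\{0\}\times[0,1]$ and $s=1$.

For part (2), restrict to $\ell^{-1}\le|\lambda|\le\ell$. At the scales $q$ given by Proposition \ref{liouville}, the frequency is within $\eta/2$ of a point of $\frac1q\Z$, where $\eta=e^{-\sigma q}$. This remains true when $\sigma$ is decreased to a rational number. So at such a scale the triple $(\lambda,0,\alpha)$ lies in one of $O(q\eta^{-1})$ fixed sets of diameter at most $\eta$. We repeat the proof of Theorem \ref{codim} with these sets and $p=2$. The resulting measures are $O(q\eta^{1/2})$, which is summable in $q$. \qed

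\subsection{Proof of Corollary \ref{small}}
For $|E|\le2$, the powers of $S_E^0$ grow at most linearly, uniformly in $E$. So there are $j$ and $c(h)>0$ such that $|A_j(E,\cdot)|_h\le e^{\pi hj/2}$ whenever $|v|_h\le c(h)$ and $|E|\le2+c(h)$, for every $\alpha$. For $E\in\Sigma_{v,\alpha}$ this gives $L_{h/2}(E)\le\pi h/2$.

A positive slope of $L_y(E)$ at $y=0^+$ would give $L_{h/2}(E)\ge\pi h$. Hence $L_y(E)$ is constant near $y=0$. This constant is zero, because the cocycle is not uniformly hyperbolic. So every energy in the spectrum is subcritical. A closed gap belongs to the spectrum, so Theorem \ref{main3}(1) applies to every label. \qed

\end{document}
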